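\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\newtheorem{lem}{Lemma}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{add}{Addendum}
\newtheorem*{cor}{Corollary}

\title[Sharp Schauder estimates for absolute minimizers]
{Sharp Schauder estimates for absolute minimizers in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every dimension $n\geq2$, the moduli of continuity
$\omega$ of the coefficients for which all absolute minimizers of
$A(x)Du\cdot Du$ are $C^1$: the condition is
$\int_0^1\sqrt{\omega(r)}\,dr/r<\infty$. For $C^\gamma$ coefficients with
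$\gamma$ small, we obtain the optimal regularity $C^{1,\gamma/2}$. We also
answer a question of Siljander, Wang and Zhou on Aronsson's equation with
$C^1$ coefficients.
\end{abstract}

\maketitle

Let $\Omega$ be an open subset of $\R^n$, $n\geq 2$, and let $A$ be a
continuous field of positive definite symmetric matrices on $\Omega$. We
set $H(x,p)=A(x)p\cdot p$. A locally Lipschitz function $u:\Omega\to\R$ is
called an absolute minimizer if
\begin{equation}\tag{AM}
\esssup_V H(x,Du)\leq \esssup_V H(x,Dw)
\end{equation}
for each open set $V\Subset\Omega$ and each Lipschitz function $w$ on
$\overline V$ which equals $u$ on $\partial V$. A modulus is a continuous,
concave, non-decreasing function $\omega$ on $[0,\infty)$ with
$\omega(0)=0$. We say that $A$ has modulus $\omega$ if
$|A(x)-A(x')|\leq\omega(|x-x'|)$ for all $x,x'\in\Omega$. Our main result
tells exactly how much continuity of $A$ makes $u$ continuously
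differentiable.

\begin{thmA}
For each $n\geq2$ and each modulus $\omega$, the following are equivalent:
\begin{enumerate}
\item $\displaystyle\int_0^1\frac{\sqrt{\omega(r)}}{r}\,dr<\infty$.
\item For all $\Omega\subset\R^n$ and all $A$ with modulus $\omega$, every
absolute minimizer is $C^1$.
\item For all $\Omega\subset\R^n$ and all $A$ with modulus $\omega$, every
absolute minimizer is differentiable at each point.
\end{enumerate}
\end{thmA}

When $A$ is the identity, the absolute minimizers, introduced by Aronsson
\cite{Ar67}, are the infinity harmonic functions, see \cite{Je}. In the
plane they are $C^1$ by Savin \cite{Sa}, $C^{1,\alpha}$ by Evans and Savin
\cite{ESa}, and $C^{1,1/3}$ by a recent work of Xu \cite{Xu}. In higher
dimension, Evans and Smart \cite{ESm} proved that they are everywhere
differentiable, and a $C^{1,\alpha}$ estimate has just been obtained in a
preprint of OpenAI \cite{OA}. Less was known for variable coefficients.
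Koskela, Shanmugalingam and Zhou \cite{KSZ} showed that blow-ups are linear
when $A$ is continuous, and asked whether a weak semi-continuity of $A$
implies $C^1$ regularity. By Theorem A, even continuity does not.
Siljander, Wang and Zhou \cite{SWZ} proved everywhere differentiability for
$A\in C^{1,1}$.

The square root appears because tilting a segment by an angle $\theta$
changes its length only at order $\theta^2$. The same effect is known for
geodesics of H\"older metrics, see \cite{LY}. The energy density does not
suffer this loss:

\begin{add}
If $A$ has modulus $\omega$ and $\int_0^1\omega(r)\,dr/r<\infty$, then, for
each absolute minimizer $u$, the function $H(x,Du)$ agrees with a
continuous function at all points where $u$ is differentiable.
\end{add}

The positive statements come from an estimate which applies to all
continuous coefficients. Let us call \emph{gauge of exponent $\beta$} a
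non-decreasing function $\sigma:(0,\infty)\to(0,\infty)$ such that
$\sigma(Mr)\leq M^\beta\sigma(r)$ for all $M\geq1$ and $r>0$.

\begin{thmB}
There exists $\beta=\beta(n)\in(0,1/3]$ with the following property. Let
$\sigma$ be a gauge of exponent $\beta$ which tends to $0$ at $0$, assume
that $|A(x)-A(x')|\leq\sigma(|x-x'|)^2$, and let $u$ be an absolute
minimizer. For each compact set $K\subset\Omega$ there is a constant $C$
such that, for all small $\rho$ and all $x,x'\in K$ with $|x-x'|\leq\rho$:
\begin{enumerate}
\item On the ball $B_\rho(x)$, the function $u$ differs from an affine
function by at most $C\rho\,\sigma(\rho)$.
\item If $\int_0^1\sigma\,dr/r<\infty$, then $u$ is $C^1$ and
$|Du(x)-Du(x')|\leq C\int_0^\rho\sigma\,dr/r$.
\item If $\int_0^1\sigma^2\,dr/r<\infty$, then $H(x,Du)$ extends to a
continuous function $\mathcal H$ on $\Omega$, and
$|\mathcal H(x)-\mathcal H(x')|\leq C\int_0^\rho\sigma^2\,dr/r$.
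\end{enumerate}
\end{thmB}

With $\sigma(r)=Cr^{\gamma/2}$, this reads:

\begin{cor}
If $A\in C^{\gamma}_{loc}$ and $0<\gamma\leq2\beta(n)$, then each absolute
minimizer is $C^{1,\gamma/2}_{loc}$, and $H(x,Du)$ is $C^\gamma_{loc}$.
\end{cor}

Neither exponent can be improved, see Appendix A. Some restriction on
$\gamma$ is needed, since Aronsson's function $|x_1|^{4/3}-|x_2|^{4/3}$ is
infinity harmonic \cite{Ar84}. Our value of $\beta(n)$ comes from a
compactness argument, and we do not determine the best one.

The question raised in \cite{SWZ} is whether the viscosity solutions of
Aronsson's equation $D_x\big(H(x,Du)\big)\cdot D_pH(x,Du)=0$ are everywhere
differentiable when $A$ is only $C^1$. The same proof gives a positive
answer. We write $X[\xi]=X\xi\cdot\xi$.

\begin{thmC}
Let $A$ be locally Lipschitz, let $\kappa$ be a constant, and let $u$ be a
continuous function which satisfies, in the viscosity sense, the two
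inequalities
$$
-\kappa(1+|Du|^3)\leq D^2u[A(x)Du]\leq\kappa(1+|Du|^3).
$$
Then $u\in C^{1,\beta(n)}_{loc}$. This applies locally to Aronsson's
equation when $A\in C^1$.
\end{thmC}

Theorem C also covers the equation $\Delta_\infty u=f$ with $f$ continuous,
whose differentiability theory was studied by Lindgren \cite{Li}.

We use two theorems of the preprint \cite{OA}, which concern equations with
constant coefficients and are stated in Appendix B. We also borrow from
\cite{OA} the addition of a linear variable and the plan of a blow-up along
exponents tending to zero. The anisotropic scaling and its limit equation
are due to Evans and Savin \cite{ESa}. Our contribution is the treatment of
the coefficients. On a cylinder of radius $\rho$ and length $\rho/\theta$,
we approximate $u$ by a multiple of the arclength of the axis, which is not
an affine function. The variation of $A$ along the axis then cancels to the
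relevant order, and only its variation over the distance $\rho$ has to be
compared with $\theta^2$. This is the source of the sharp exponents.

Cylinders are studied in Section 1, and the main estimate is proved in
Section 2. The three theorems are deduced in Section 3, with the help of
the examples of Appendix A.

\section{Thin cylinders}

We consider the Riemannian metric $g=A^{-1}$, and write
$\langle w,w'\rangle_x=g(x)w\cdot w'$ and $|w|_x$ for its scalar product
and its norm. Let $B$ be the open unit ball of $\R^n$. A
\emph{configuration of exponent} $\beta\leq1/3$ is a triple $(g,\sigma,u)$
such that:
\begin{itemize}
\item $\sigma$ is a gauge of exponent $\beta$, and $\sigma(1)\geq1$.
\item $g$ is continuous on $B$, $I/2\leq g\leq2I$, and
$|g(x)-g(x')|\leq\sigma(|x-x'|)^2$.
\item $u$ is a $1$-Lipschitz absolute minimizer on $B$.
\end{itemize}
Note that $\sigma(r)\geq r^\beta$ for $r\leq1$. We do not require here that
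$\sigma$ tend to $0$.

In order to avoid critical points, we work on $G=B\times\R\subset\R^d$,
$d=n+1$, with the function $U(x,b)=u(x)+b$ and the metric $g+db^2$. This
metric is still denoted by $g$, and its length distance by $\dist$. The
function $U$ is $\sqrt2$-Lipschitz, and satisfies comparison with cones by
Lemma \ref{cones} of Appendix B. For $z=(x,b)\in G$, we set $D(z)=1-|x|$.

Let $z\in G$, let $e$ be a vector with $|e|_z=1$, and put
$\tau(h)=\langle e,h\rangle_z$. Given $\rho,\theta>0$, we define
$$
Z=\big\{z+h:\ |\tau(h)|\leq\rho/\theta,\ |h-\tau(h)e|_z\leq\rho\big\},
\qquad
L_{z,e}(z+h)=\int_0^{\tau(h)}|e|_{z+re}\,dr .
$$
A pair $(e,s)$, with $s\geq0$, is called a \emph{$\theta$-fit at
$(z,\rho)$} if $Z\subset G$ and
$$
|U-U(z)-sL_{z,e}|\leq\theta\rho\quad\text{on }Z .
$$
A $\theta$-fit is a $\theta'$-fit for each $\theta'\geq\theta$. We denote
by $\Theta(z,\rho)$ the infimum of the numbers $\theta$ for which a fit
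exists. Taking $s=0$, we see that $\Theta(z,\rho)\leq4$ when
$\rho\leq D(z)/4$.

Each $\theta$-fit with $\theta\leq1/2$ satisfies
\begin{equation}\label{slope}
1/4\leq s\leq5 .
\end{equation}
Indeed, $Z$ contains the points $z+h$ with $|h|_z\leq\rho$, and the
integrand in $L_{z,e}$ lies in $[1/2,2]$. For $h=(0,\rho)$, the increment
of $U$ is $\rho$ and $|L_{z,e}|\leq2\rho$, which gives the lower bound. For
$h=\rho e$, the increment of $U$ is at most $2\rho$ and
$L_{z,e}\geq\rho/2$, which gives the upper bound. Since the integrand
differs from $1$ by at most $C\sigma(\rho)^2$ for $|r|\leq\rho$, we also
have
\begin{equation}\label{ball}
|U(z+h)-U(z)-s\langle e,h\rangle_z|\leq\big(\theta+C\sigma(\rho)^2\big)\rho
\quad\text{for }|h|\leq\rho/2 .
\end{equation}

For the rest of this section, we fix a $\theta$-fit $(e_0,s_0)$ at
$(z_0,\rho)$, called the reference fit. We set
$$
\eps=\frac{\sigma(\rho)^2}{\theta^2},\qquad
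\delta=\theta+\frac{\rho}{\theta D(z_0)},
$$
and we assume that $\theta\leq1/2$ and $\eps\leq1$. We use affine
coordinates $(x',x_d)\in\R^n\times\R$ in which $z_0=0$, $g(z_0)=I$ and
$e_0=(0,1)$. They distort Euclidean lengths by a factor at most $\sqrt2$.
Let
$$
k(x_d)=|e_0|_{(0,x_d)},\qquad
\ell(x',x_d)=\int_0^{x_d}k,\qquad
\Phi(y,t)=(\rho y,\rho t/\theta).
$$
Then $\ell=L_{z_0,e_0}$. We define the rescaled function $v$ by
\begin{equation}\label{defv}
U\circ\Phi=U(z_0)+s_0\,\ell\circ\Phi+s_0\theta\rho\,v .
\end{equation}
Let $Q_M=\{|y|\leq M,\ |t|\leq M\}$. We have $v(0)=0$, and $|v|\leq4$ on
$Q_1$ by \eqref{slope}.

In the three lemmas below, a number $M\geq4$ is given, $\delta$ is assumed
small enough in terms of $M$, and the constants, including those implied by
$O(\cdot)$, depend only on $M$. In particular, all the points that we
consider belong to $G$. Since $\sigma(Kr)^2\leq K\sigma(r)^2$ for $K\geq1$,
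we have, at the points $x=(x',x_d)$ with $|x|=O(\rho/\theta)$,
\begin{equation}\label{metric}
|g(x)-I|=O(\eps\theta),\qquad
|g(x)-g(0,x_d)|\leq C\eps\theta^2\max(1,|x'|/\rho).
\end{equation}
Given two points $\zeta_0$ and $\zeta=\zeta_0+(\Delta y,\Delta t)$, we
write $\Delta v=v(\zeta)-v(\zeta_0)$ and
$\Delta\ell=\ell(\Phi\zeta)-\ell(\Phi\zeta_0)$. We first express a tilted
cylinder in these variables.

\begin{lem}\label{tilt}
Let $\zeta_0,\zeta\in Q_M$ and $|p|\leq M$. Set $z=\Phi\zeta_0$ and
$z+h=\Phi\zeta$, and let $e$ be the positive multiple of $(\theta p,1)$
with $|e|_z=1$. Then
\begin{gather}
\tau(h)=\frac\rho\theta\big(\Delta t+O(\theta)\big),\qquad
|h-\tau(h)e|_z=\rho\big(|\Delta y-p\Delta t|+O(\theta)\big),\label{shape}\\
L_{z,e}(z+h)=\Delta\ell
+\theta\rho\Big(p\cdot\Delta y-\frac{|p|^2}2\Delta t+O(\eps+\theta)\Big).
\label{model}
\end{gather}
Consequently, if $s=s_0(1+\theta^2a)$ with $a\in\R$, then
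\begin{multline}\label{identity}
\frac{U(z+h)-U(z)-sL_{z,e}(z+h)}{s_0\theta\rho}\\
=\Delta v-p\cdot\Delta y-\Big(a-\frac{|p|^2}2\Big)\Delta t
+O(\eps+\theta+|a|\theta).
\end{multline}
\end{lem}

\begin{proof}
Put $w=(\theta p,1)$ and $\eta=\Delta y-p\Delta t$, so that
$h=(\rho/\theta)\Delta t\,w+\rho(\eta,0)$. By \eqref{metric}, we have
$|w|_z=1+O(\theta)$ and
$\langle(\eta,0),w\rangle_z=\theta p\cdot\eta+O(\eps\theta)$. The
orthogonal projection of $h$ on the axis is therefore
$$
\tau(h)e=\frac\rho\theta\,Tw,\qquad
T=\Delta t+\theta^2\big(p\cdot\eta+O(\eps+\theta)\big),
$$
and \eqref{shape} follows. At the point $x=\Phi(\zeta_0+r(p,1))$, with $r$
between $0$ and $T$, we use the second estimate of \eqref{metric} for the
entry $g_{dd}$ and the first one for the other entries. We get
$|w|_x^2=k(x_d)^2+\theta^2|p|^2+O(\eps\theta^2)$. Since $k=1+O(\theta)$,
$$
|w|_x=k(x_d)+\theta^2\big(|p|^2/2+O(\eps+\theta)\big).
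$$
Now $L_{z,e}(z+h)=(\rho/\theta)\int_0^T|w|_x\,dr$ and
$\Delta\ell=(\rho/\theta)\int_0^{\Delta t}k(x_d)\,dr$. Their difference is
$\theta\rho\,(p\cdot\eta+|p|^2\Delta t/2+O(\eps+\theta))$, which is
\eqref{model}. In particular
$L_{z,e}(z+h)=(\rho/\theta)(\Delta t+O(\theta))$. Together with
\eqref{defv} and \eqref{model}, this gives \eqref{identity}.
\end{proof}

\begin{lem}\label{compare}
Let $\zeta_0\in Q_M$ be such that $|v|\leq M$ on $\zeta_0+Q_{1/M}$. Let
$(e,s)$ be a $\theta$-fit at $(\Phi\zeta_0,R\rho)$, where
$1/M\leq R\leq M$. Then $e$ is a positive multiple of $(\theta p,1)$ and
$s=s_0(1+\theta^2a)$, with $p=O(1)$ and $a=O(1)$. Moreover,
\begin{equation}\label{sheared}
\Big|\Delta v-p\cdot\Delta y-\Big(a-\frac{|p|^2}2\Big)\Delta t\Big|
\leq4R+O(\eps+\theta)
\end{equation}
whenever $|\Delta t|\leq R/2$ and $|\Delta y-p\Delta t|\leq R/2$.
\end{lem}

\begin{proof}
Let $z=\Phi\zeta_0$ and $|h|\leq\rho/(4M)$. The increment $U(z+h)-U(z)$
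equals $s_0e_0\cdot h+O(\theta\rho)$ by \eqref{defv}, and it equals
$se\cdot h+O(\theta\rho)$ by \eqref{ball} and \eqref{metric}. Hence
$se-s_0e_0=O(\theta)$. In view of \eqref{slope}, the vector $e$ has the
stated form, with $p=O(1)$.

We can thus apply Lemma \ref{tilt}, with a larger value of $M$. By
\eqref{shape}, the points with $|\Delta t|\leq R/2$ and
$|\Delta y-p\Delta t|\leq R/2$ are mapped by $\Phi$ into the cylinder of
the fit. At these points, the left-hand side of \eqref{identity} is bounded
in absolute value by $R/s_0\leq4R$. Let us take $\Delta y=p\Delta t$ and
$\Delta t=c$, where $c>0$ depends only on $M$ and is so small that
$c\leq R/2$ and $\zeta\in\zeta_0+Q_{1/M}$. We obtain
$c|a|\leq O(1)+O(|a|\theta)$, hence $a=O(1)$. Then \eqref{sheared} follows
from \eqref{identity}.
\end{proof}

The last lemma describes the distance. A short curve might leave the
cylinder in order to reach a region where the metric is smaller. We show
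that the gain, which is at most linear in the size of the detour, is beaten
by its quadratic cost.

\begin{lem}\label{distance}
Assume in addition that $\eps$ is small enough in terms of $M$. If
$\zeta_0,\zeta\in Q_M$ and $\Delta t\geq1/M$, then
$$
\dist(\Phi\zeta_0,\Phi\zeta)=\Delta\ell
+\theta\rho\Big(\frac{|\Delta y|^2}{2\Delta t}+O(\eps+\theta)\Big).
$$
\end{lem}

\begin{proof}
For $p=\Delta y/\Delta t$, the number $L_{z,e}(z+h)$ of Lemma \ref{tilt} is
the length of the segment between the two points. So \eqref{model} gives
the upper bound.

Let us now consider a curve between these points whose length $\lambda$ is
at most that of the segment. It remains in the region
$|x|=O(\rho/\theta)$. Let $\Lambda\rho$ be the Euclidean length of its
projection on the variables $x'$, and let $K$ be the maximum of
$\max(1,|x'|/\rho)$ along the curve. We have $\Lambda\geq|\Delta y|$,
$K\leq M+\Lambda$ and $K=O(1/\theta)$. By \eqref{metric} and the inequality
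$2\theta|w_d||w'|\leq\theta^2w_d^2+|w'|^2$, each vector $w=(w',w_d)$ at a
point of the curve satisfies
$$
|w|_x^2\geq(1-CK\eps\theta^2)\,k(x_d)^2w_d^2+(1-C\eps)|w'|^2 ,
$$
and both coefficients are positive. Since $k(x_d)w_d=d\ell(w)$, Minkowski's
inequality yields
$$
\lambda^2\geq(1-CK\eps\theta^2)(\Delta\ell)^2+(1-C\eps)\Lambda^2\rho^2
\geq(\Delta\ell)^2+\rho^2\big(\Lambda^2-C'\eps(1+\Lambda^2)\big).
$$
When $C'\eps\leq1$, the right-hand side is non-decreasing in $\Lambda$, so
that $\lambda^2\geq(\Delta\ell)^2+\rho^2(|\Delta y|^2-O(\eps))$. We
conclude by taking the square root, recalling that
$\Delta\ell=(\rho/\theta)(\Delta t+O(\theta))$.
\end{proof}

\section{The decay of the aperture}

This section is devoted to the following estimate.

\begin{prop}\label{key}
There exist $\beta\in(0,1/3]$ and $N\geq1$, depending only on $n$, such
that each configuration of exponent $\beta$ satisfies
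$$
\Theta(z,\rho)\leq N\sigma\big(\rho/D(z)\big)
\quad\text{for all }z\in G\text{ and }0<\rho\leq D(z)/4 .
$$
\end{prop}

We need first a qualitative version.

\begin{lem}\label{flat}
Let $(g_i,\sigma_i,u_i)$ be a sequence of configurations. If
$\sigma_i(\rho_i)\to0$ and $\rho_i/D(z_i)\to0$, then
$\Theta_i(z_i,\rho_i)\to0$.
\end{lem}

\begin{proof}
It is enough to prove this along a subsequence. We may assume that the
metrics $g_i(z_i+\rho_ih)$ converge, locally uniformly in $h\in\R^d$, to a
constant metric $g_\infty$, and that the functions
$(U_i(z_i+\rho_ih)-U_i(z_i))/\rho_i$ converge to a Lipschitz function
$U_\infty$. The rescaled distances converge locally uniformly, because
$I/2\leq g_i\leq2I$ keeps almost minimizing curves in bounded sets. So
$U_\infty$ satisfies comparison with the cones of $g_\infty$. By Lemma
\ref{visc} and Proposition \ref{OA1}, applied in coordinates where
$g_\infty=I$, it is linear. It is not zero, since its derivative in $b$ is
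$1$. Let us write $U_\infty(h)=s\,g_\infty e\cdot h$, with $s>0$ and
$g_\infty e\cdot e=1$. For each fixed $\theta>0$, the pair
$(e/|e|_{z_i},s)$ is a $\theta$-fit at $(z_i,\rho_i)$ when $i$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Adding a positive constant to $\sigma$ gives a configuration with the same
exponent and the same function $\Theta$. It is thus enough to consider
gauges with $\inf\sigma>0$. For such a gauge, the supremum of
$\Theta(z,\rho)/\sigma(\rho/D(z))$ is finite. If the statement is false,
there is, for each $i\geq3$, a configuration of exponent $1/i$ for which
this supremum $N_i$ is finite and larger than $i$. We choose
$(z_i,\rho_i)$ such that, with $D_i=D(z_i)$,
\begin{equation}\label{choice}
\theta_i:=4\,\Theta_i(z_i,\rho_i)>2N_i\,\sigma_i(\rho_i/D_i).
\end{equation}
Since $\theta_i\leq16$, we have $\sigma_i(\rho_i/D_i)\to0$. This quantity
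bounds both $\sigma_i(\rho_i)$ and $\rho_i/D_i$. Therefore $\theta_i\to0$
by Lemma \ref{flat}, and \eqref{choice} shows that
$$
\eps_i=\sigma_i(\rho_i)^2/\theta_i^2\to0,\qquad
\rho_i/(\theta_iD_i)\to0 .
$$
We take as reference a $\theta_i$-fit at $(z_i,\rho_i)$, with slope $s_i$,
and denote by $\Phi_i$ and $v_i$ the objects of Section 1. For each $M$,
the lemmas of that section apply when $i$ is large.

Let us fix $M$ and $R>0$. For large $i$, all points $z\in\Phi_i(Q_M)$
satisfy $D(z)\geq D_i/2\geq4R\rho_i$, and
\begin{equation}\label{allfits}
\Theta_i(z,R\rho_i)\leq N_i\sigma_i(2R\rho_i/D_i)
\leq\max(1,2R)^{1/i}\,\frac{\theta_i}2<\theta_i .
\end{equation}
So there is a $\theta_i$-fit at each such $(z,R\rho_i)$.

\medskip\noindent\textbf{Claim 1.} \emph{A subsequence of $v_i$ converges
locally uniformly on $\R^n\times\R$. The limit $v$ satisfies the condition
\eqref{fits} of Appendix B with $C_0=8$.}

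We first apply Lemma \ref{compare} with $\zeta_0=0$ and $R=2^j$, $j\geq0$.
It provides vectors $p_{i,j}$, and we can take $p_{i,0}=0$. Comparing the
inequalities \eqref{sheared} for $j$ and $j+1$ on the set $\Delta t=0$,
$|\Delta y|\leq2^{j-1}$, we find $|p_{i,j+1}-p_{i,j}|\leq24+o(1)$ as
$i\to\infty$. Hence $|p_{i,j}|\leq25j$ for fixed $j$ and large $i$. The set
on which \eqref{sheared} holds then contains $Q_K$ as soon as
$K(1+25j)\leq2^{j-1}$. Since $j$ is arbitrary, the sequence $v_i$ is
bounded on each compact set.

We can now apply Lemma \ref{compare} at all the points $\zeta_0$ of $Q_K$,
with any fixed $R>0$. For $|\zeta-\zeta_0|$ smaller than a constant
depending on $K$ and $R$, it gives
$$
|v_i(\zeta)-v_i(\zeta_0)|\leq4R+C(K,R)|\zeta-\zeta_0|+o(1),
$$
uniformly in $\zeta_0$. Choosing first $R$, and then $|\zeta-\zeta_0|$,
small, we see that the sequence is equicontinuous on compact sets. We
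extract a convergent subsequence. For given $\zeta_0$ and $R$, the
coefficients $p$ and $a$ in \eqref{sheared} are bounded. Any of their limit
points satisfies \eqref{fits} with radius $R/2$ and $C_0=8$.

\medskip\noindent\textbf{Claim 2.} \emph{The function $v$ is a viscosity
solution of $D^2v[(D_yv,1)]=0$.}

Let us fix $\zeta_0=(y_0,t_0)$ and $E\in\R$, and consider the functions
$$
\zeta\longmapsto\frac{U_i(\Phi_i\zeta)
-s_i(1+\theta_i^2E)\dist(\Phi_i\zeta_0,\Phi_i\zeta)}{s_i\theta_i\rho_i}.
$$
By \eqref{defv} and Lemma \ref{distance}, after the addition of constants
they converge, locally uniformly in $\{t>t_0\}$, to
$$
v(y,t)-E(t-t_0)-\frac{|y-y_0|^2}{2(t-t_0)} .
$$
By comparison with cones, their maximum on a closed ball of $\{t>t_0\}$ is
reached on its boundary. The limit has the same property, hence it has no
strict local maximum. Lemma \ref{visc} shows that $v$ is a sub-solution.
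The same argument, applied to $-U_i$ in $\{t<t_0\}$, shows that $-v(y,-t)$
is a sub-solution, which means that $v$ is a super-solution.

\medskip
By the two claims and Proposition \ref{OA2}, the function $v$ is affine.
Since $v(0)=0$, we can write $v(y,t)=p\cdot y+(a-|p|^2/2)t$. Let $e_i'$ be
the unit vector at $z_i$ in the direction $(\theta_ip,1)$, and let
$s_i'=s_i(1+\theta_i^2a)$. The cylinder with center $z_i$, direction
$e_i'$, radius $\rho_i$ and half-length $8\rho_i/\theta_i$ is contained in
$\Phi_i(Q_M)$ for a fixed $M$. On this set, \eqref{identity} gives
$$
|U_i-U_i(z_i)-s_i'L_{z_i,e_i'}|=o(\theta_i\rho_i).
$$
For large $i$, the pair $(e_i',s_i')$ is therefore a $(\theta_i/8)$-fit at
$(z_i,\rho_i)$. This is impossible, since
$\Theta_i(z_i,\rho_i)=\theta_i/4>0$.
\end{proof}

\section{The gradient and the energy density}

\begin{proof}[Proof of Theorem B]
The statement is local. Near a given point, we make a linear change of
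variables so that $A=I$ at this point, we dilate a small ball onto $B$, and
we multiply $A$, $u$ and $\sigma$ by suitable constants. We obtain a
configuration of exponent $\beta$, and it is enough to consider the points
$z\in G$ with $D(z)\geq1/2$.

Set $\theta(\rho)=2N\sigma(\rho)$. For small $\rho$, Proposition \ref{key}
provides a $\theta(\rho)$-fit at $(z,\rho)$. We denote its slope by
$s(z,\rho)$ and its direction by $e$, and we put
$P(z,\rho)=s(z,\rho)g(z)e$. The norm of the covector $P(z,\rho)$ for the
metric at $z$ is $s(z,\rho)$. By \eqref{ball},
\begin{equation}\label{affine}
|U(z+h)-U(z)-P(z,\rho)\cdot h|\leq C\rho\,\sigma(\rho)
\quad\text{for }|h|\leq\rho/2 .
\end{equation}
This proves the first assertion.

Let $|z-z'|\leq\rho/8$ and $\rho/2\leq\rho'\leq\rho$. We claim that
\begin{equation}\label{steps}
|P(z,\rho)-P(z',\rho')|\leq C\sigma(\rho),\qquad
|s(z,\rho)-s(z',\rho')|\leq C\sigma(\rho)^2 .
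\end{equation}
The first inequality is obtained by comparing the two estimates
\eqref{affine} on the ball $B_{\rho/4}(z')$. For the second, we take the
fit at $(z,\rho)$ as reference. Then $\eps=1/(4N^2)$, and $\delta$ tends to
$0$ with $\rho$ because $\rho/\theta(\rho)\leq\rho^{1-\beta}$. The fit at
$(z',\rho')$ is also a $\theta(\rho)$-fit, and
$\Phi^{-1}(z')+Q_{1/4}\subset Q_1$. Lemma \ref{compare} applies with $M=4$,
and the bound $a=O(1)$ is the desired inequality.

We finish with Campanato's summation over dyadic scales \cite{Ca}. If
$\int_0^1\sigma\,dr/r$ is finite, then \eqref{steps} shows that $P(z,\rho)$
has a limit $P(z)$ as $\rho\to0$, with
$|P(z,\rho)-P(z)|\leq C\int_0^\rho\sigma\,dr/r$. By \eqref{affine}, $U$ is
differentiable at $z$ and $DU(z)=P(z)$. Applying \eqref{steps} with
$\rho=\rho'=8|z-z'|$, we get the second assertion. Similarly, if
$\int_0^1\sigma^2\,dr/r$ is finite, then $s(z,\rho)$ has a limit
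$s(z)\in[1/4,5]$, and
$|s(z)-s(z')|\leq C\int_0^{|z-z'|}\sigma^2\,dr/r$. If $u$ is differentiable
at $x$ and $z=(x,0)$, then \eqref{affine} implies that
$P(z,\rho)\to(Du(x),1)$. Hence $H(x,Du(x))=s(z)^2-1$, which proves the
third assertion.
\end{proof}

\begin{proof}[Proof of Theorem A and of the Addendum]
We may assume that $\omega$ is not identically zero, since otherwise we can
use the modulus $r$ in the following argument. The function
$$
\sigma(\rho)=\sup_{M\geq1}M^{-\beta}\sqrt{\omega(\min(M\rho,1))}
$$
is a gauge of exponent $\beta$. It tends to $0$ at $0$, and
$\sigma^2\geq\omega$ on $(0,1]$. For $q=1$ or $2$, splitting the range of
$M$ into the intervals $[2^j,2^{j+1}]$, we get
\begin{align*}
\sum_{k\geq0}\sigma(2^{-k})^q
&\leq\sum_{j,k\geq0}2^{-jq\beta}\,\omega\big(\min(2^{j+1-k},1)\big)^{q/2}\\
&=\sum_{j\geq0}2^{-jq\beta}
\Big((j+1)\,\omega(1)^{q/2}+\sum_{k\geq0}\omega(2^{-k})^{q/2}\Big).
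\end{align*}
So $\int_0^1\sigma^q\,dr/r$ is finite when $\int_0^1\omega^{q/2}\,dr/r$ is.
Theorem B, applied on small balls, gives the Addendum and the implication
from (1) to (2). Clearly (2) implies (3). Finally, the example of Section
\ref{spiral} shows that (3) implies (1).
\end{proof}

\begin{proof}[Proof of Theorem C]
Let us first check that $u$ is locally Lipschitz. Given $x_0$, we use
coordinates in which $A(x_0)=I$, and set $r=|x-x_0|$ and
$\varphi=M(r-\mu r^2)$, with $M\geq1$. Since $A=I+O(r)$, we have, for
$0<r\leq1/(4\mu)$,
$$
D^2\varphi[AD\varphi]=M^3(1-2\mu r)^2\big(-2\mu(1+O(r))+O(r)\big).
$$
This is less than $-\kappa(1+|D\varphi|^3)$ for $0<r\leq r_0$, where $\mu$
is large, $r_0$ is small, and both are independent of $M$. If $M$ is so
large that $|u-u(x_0)|\leq\varphi$ for $r=r_0$, the viscosity inequalities
give the same bound for $r\leq r_0$. All these constants are locally
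uniform in $x_0$.

After rescaling, we may thus assume that $u$ and $g$ are $1$-Lipschitz on
$B$, that $I/2\leq g\leq2I$, and that
\begin{equation}\label{ineq}
-1\leq D^2u[ADu]\leq1
\end{equation}
in the viscosity sense. The function $U$ satisfies the same inequalities
for the matrix $A\oplus1$, by the argument used in \cite{OA} for $A=I$.
Indeed, if $\phi$ touches $U$ from above at $(x_0,b_0)$, then $\phi_b=1$
and $\phi_{bb}\geq0$ at this point. This settles the case where
$p=D_x\phi$ vanishes. Otherwise, let $l$ be an affine function with
$l(x_0)=b_0$ and $Dl\cdot A(x_0)p=1$. Then $\psi(x)=\phi(x,l(x))-l(x)$
touches $u$ from above at $x_0$, with $D\psi=p$ and
$D^2\psi[Ap]=D^2\phi[(Ap,1)]$. Tests from below are treated in the same
way.

We claim that Proposition \ref{key} holds, possibly with a smaller $\beta$,
for the triples $(g,\sigma,u)$ in which absolute minimality is replaced by
these assumptions. Minimality was used only to identify the equations of
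two limits. In Lemma \ref{flat}, the rescaled functions satisfy
\eqref{ineq} with bounds $\pm\rho_i$, so that $U_\infty$ is infinity
harmonic for $g_\infty$ by the stability of viscosity solutions. In Claim
2, we note that \eqref{choice} gives $\theta_i\geq N_i\rho_i^{1/3}$, hence
$\rho_i=o(\theta_i^3)$. Let us drop the index $i$. On $\Phi(Q_M)$ we have
$$
g-I=O(\rho/\theta)=o(\theta),\qquad
\ell-x_d=O(\rho^2/\theta^2)=o(\theta\rho).
$$
We can thus replace $\ell$ by $x_d$ in \eqref{defv} without changing the
limit $v$. A test function $\psi(y,t)$ then corresponds to the test
function $\phi=s_0x_d+s_0\theta\rho\,\psi\circ\Phi^{-1}$ for $U$, and
$$
D^2\phi[g^{-1}D\phi]
=\frac{s_0^3\theta^3}{\rho}\,D^2\psi\big[(D_y\psi,1)+o(1)\big].
$$
Since $\theta^3/\rho\to\infty$, Claim 2 follows again by stability. The
proof of Theorem B, with $\sigma(r)=2r^\beta$, now shows that $u$ is
$C^{1,\beta}_{loc}$. We take for $\beta(n)$ the smaller of the two
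exponents obtained.

When $A\in C^1$, Aronsson's equation reads
$2D^2u[ADu]=-\sum_k(\partial_kA)[Du]\,(ADu)_k$, and its right-hand side is
locally bounded by a multiple of $|Du|^3$.
\end{proof}

\appendix
\section{Examples}

The following remark produces absolute minimizers on $\R^n$. Let $f$ be a
locally Lipschitz function with $H(x,Df)=1$ almost everywhere. Assume that
each non-empty bounded open set $V$ contains a non-constant arc whose two
ends are on $\partial V$, and along which the increment of $f$ equals the
length. Then $f$ is an absolute minimizer. Indeed, a competitor $w$ has the
same increment along this arc, and \eqref{curves} below implies that
$\esssup_VH(x,Dw)\geq1$. Where $f$ is $C^1$, the integral curves of the
vector field $ADf$ have unit speed for $g$, and $f$ increases along them at
unit rate. They will provide the arcs.

\subsection{The exponents of the Corollary}
Let $0<\gamma\leq1$ and
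$$
A(x)=\frac{I}{1+|x_2|^\gamma},\qquad
f(x)=x_1+\frac{|x_2|^{1+\gamma/2}}{1+\gamma/2}.
$$
Then $A\in C^\gamma$, $f\in C^1$ and $H(x,Df)=1$. Integral curves exist
through each point by Peano's theorem, and they leave each bounded set in
both time directions. So $f$ is an absolute minimizer. Its gradient is not
H\"older continuous with any exponent larger than $\gamma/2$.

Now let $A(x)=(1+|x_2|^\gamma)I$ and $u(x)=x_1$. If $w=u$ on $\partial V$,
then, on almost every line parallel to the first axis which meets $V$, we
have $\partial_1w\geq1$ on a subset of $V$ of positive length. Hence
$\esssup_VH(x,Dw)\geq\sup_V(1+|x_2|^\gamma)$, and $u$ is an absolute
minimizer. Its energy density $1+|x_2|^\gamma$ is no better than
$C^\gamma$.

\subsection{A minimizer which is not differentiable}\label{spiral}
Let $\omega$ be a modulus such that $\int_0^1\sqrt\omega\,dr/r=\infty$. We
start in the plane. Set $\rho_k=64^{-k}$ and
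$\theta_k=\sqrt{c\,\omega(\rho_k)}$ for $k\geq0$, where $c>0$ is a small
constant with $\theta_0\leq1$. Then $\theta_k\to0$, $\sum\theta_k=\infty$,
and $\theta_k/8\leq\theta_{k+1}\leq\theta_k$ by concavity. Let $e_k$ be the
unit vector of angle $\sum_{j<k}\theta_j$, and let
$$
R_k=\big\{x:\ |x\cdot e_k^\perp|\leq\rho_k,\ |x\cdot e_k|\leq\rho_k/\theta_k\big\}.
$$
The half-length of $R_{k+1}$ is at most $\rho_k/(8\theta_k)$, its
half-width is $\rho_k/64$, and its axis makes the angle $\theta_k$ with
that of $R_k$. Hence $R_{k+1}\subset\frac14R_k$.

Let $\chi$ be a smooth function with compact support in $(-1,1)^2$, equal
to $1$ on $[-1/2,1/2]^2$. In terms of the coordinates
$Y=x\cdot e_k^\perp/\rho_k$ and $T=\theta_k\,x\cdot e_k/\rho_k$, we define
\begin{gather*}
h_k(x)=\chi(Y,T)\,(e_{k+1}-e_k)\cdot x=\theta_k\rho_kF_k(Y,T),\\
F_k(Y,T)=\chi(Y,T)\Big(\frac{\sin\theta_k}{\theta_k}\,Y
-\frac{1-\cos\theta_k}{\theta_k^2}\,T\Big).
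\end{gather*}
The functions $F_k$ are bounded in $C^2$. We set
$f(x)=e_0\cdot x+\sum_kh_k(x)$. This function is continuous, and it is
smooth outside of the origin. On $R_k\setminus R_{k+1}$, it equals
$e_k\cdot x+h_k(x)$. The function
$$
m_k=|e_k+Dh_k|^2-1
=\theta_k^2\big(2\partial_TF_k+\theta_k^2(\partial_TF_k)^2+(\partial_YF_k)^2\big)
$$
vanishes outside of $R_k$, and also on $\frac12R_k$, where
$e_k+Dh_k=e_{k+1}$. The $m_k$ have disjoint supports, and $|Df|^2=1+m$
outside of the origin, with $m=\sum_km_k$. In particular $f$ is Lipschitz.
Since $\omega$ is concave and non-decreasing,
$$
|m_k(x)-m_k(x')|\leq C\theta_k^2\min(1,|x-x'|/\rho_k)
\leq Cc\,\omega(|x-x'|).
$$
At most two indices contribute to $m(x)-m(x')$. For small $c$, we thus have
$|m|\leq1/2$, and the field $A=(1+m)^{-1}I$ has modulus $\omega$. In
dimension $n$, we use the same formula for $A$, with $f$ and $m$ depending
only on the first two variables. Then $H(x,Df)=1$ outside of
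$S=\{x_1=x_2=0\}$.

The disc of radius $\rho_k$ is contained in $R_k$, where
$f=e_k\cdot x+\sum_{j\geq k}h_j$. Hence, in the plane,
\begin{equation}\label{turn}
f(\rho_kx)/\rho_k=e_k\cdot x+O(\theta_k)\quad\text{for }|x|\leq1 .
\end{equation}
The vectors $e_k$ accumulate at every point of the unit circle, so $f$ is
not differentiable at the origin.

It remains to find the arcs. If $V$ does not meet $S$, any maximal integral
curve of $ADf$ in $V$ is suitable. If $V$ meets $S$, it contains a point
outside of $S$ where $f=0$, because \eqref{turn} shows that $f$ changes
sign on arbitrarily small circles around $S$. Along the integral curve
starting from this point, the value of $f$ equals the time. Since $f=0$ on
$S$, this curve never reaches $S$, and it can be followed in both
directions up to $\partial V$. So $f$ is an absolute minimizer.

\section{Cones and Liouville theorems}

We collect here the facts used in the text. Let $g=A^{-1}$ be continuous.
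If $w$ is Lipschitz and $H(x,Dw)\leq a^2$ almost everywhere in an open set
$V$, with $a\geq0$, then
\begin{equation}\label{curves}
|w(x)-w(x')|\leq a\cdot\operatorname{length}_g(\Gamma)
\end{equation}
for each Lipschitz arc $\Gamma$ in $V$ with ends $x$ and $x'$. This is seen
by mollifying $w$, since $A$ is continuous, and it extends by continuity to
arcs whose ends are on $\partial V$. Also, the function $\dist(x_0,\cdot)$
satisfies $H\leq1$ wherever it is differentiable.

We say that $u$ satisfies \emph{comparison with cones} if, for each $a>0$,
each $x_0$, and each relatively compact open set $V$ with
$x_0\notin\overline V$, both functions $\pm u-a\dist(x_0,\cdot)$ reach
their maximum over $\overline V$ on $\partial V$. This notion comes from
\cite{CEG}. The first part of the next lemma is classical, see
\cite{CDP,KSZ}.

\begin{lem}\label{cones}
In each configuration, $u$ satisfies comparison with cones in $B$, and $U$
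satisfies comparison with cones in $G$.
\end{lem}

\begin{proof}
Write $r=\dist(x_0,\cdot)$, let $c=\max_{\partial V}(u-ar)$, and assume
that $W=\{x\in V:u>c+ar\}$ is not empty. By (AM), $H(x,Du)\leq a^2$ almost
everywhere in $W$. Given $x\in W$ and $\eta>0$, we follow a curve from $x$
to $x_0$, of length less than $r(x)+\eta$, up to its first point on
$\partial W$. By \eqref{curves}, we get $u(x)\leq c+a(r(x)+\eta)$. For
small $\eta$, this contradicts $x\in W$. The same argument applies to $-u$.

For $U$, we may take the vertex at $(x_0,0)$. Assume that
$$
F(x,b)=u(x)+b-a\sqrt{r(x)^2+b^2}
$$
reaches its maximum over $\overline V$ at $(x,b)\in V$, and not on
$\partial V$. If $r(x)=0$, then $b\neq0$, and the condition
$\partial_bF=0$ forces $a=1$ and $b>0$. Then $F$ is constant on the
vertical half-line above $(x,b)$, which meets $\partial V$, a
contradiction. So $r(x)>0$, and $\partial_bF=0$ gives $a>1$ and $b=b(x)$,
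where $b(\cdot)=r/\sqrt{a^2-1}$. On the graph of $b(\cdot)$, we have
$F=u-\sqrt{a^2-1}\,r$. The open set $V'=\{x':(x',b(x'))\in V\}$ contains
$x$ and is relatively compact in $B\setminus\{x_0\}$, and the graph over
$\partial V'$ lies in $\partial V$. This contradicts the first part. For
$-U$, we change $b$ into $-b$.
\end{proof}

For the equations below, a sub-solution is a function for which the
operator is non-negative on each $C^2$ function touching it from above.

\begin{lem}\label{visc}
A continuous function on $\R^d$ which satisfies comparison with Euclidean
cones is a viscosity solution of $\Delta_\infty w:=D^2w[Dw]=0$. A
continuous function $v$ on $\R^n\times\R$ is a sub-solution of
$D^2v[(D_yv,1)]=0$ if, for all $E$, $y_0$ and $t_0$, the difference between
$v$ and
$$
\varphi(y,t)=E(t-t_0)+\frac{|y-y_0|^2}{2(t-t_0)}
$$
has no strict local maximum in $\{t>t_0\}$.
\end{lem}

\begin{proof}
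We start with the second assertion. Let $\psi$ touch $v$ from above at
$\zeta$, set $p=D_y\psi(\zeta)$ and $\xi=(p,1)$, and assume that
$D^2\psi(\zeta)[\xi]<0$. We take $(y_0,t_0)=\zeta-r\xi$ with $r>0$, and
$E=\psi_t(\zeta)+|p|^2/2$. At $\zeta$, we have $D\varphi=D\psi$ and
$D^2\varphi[(\eta,\tau)]=|\eta-p\tau|^2/r$. The kernel of this form is
$\R\xi$, on which $D^2\psi$ is negative definite. For small $r$, the form
$D^2(\psi-\varphi)$ is thus negative definite, and $v-\varphi$ has a strict
local maximum at $\zeta$. The first assertion, which is in \cite{CEG}, is
proved in the same way, with the cone of slope $|D\psi|$ whose vertex is at
distance $r$ in the direction $-D\psi$.
\end{proof}

We finally state the two results that we quote without proof. The first one
is Theorem 1.1 of \cite{OA}. Its last sentence follows by applying the
estimate on balls whose radii tend to infinity.

\begin{prop}\label{OA1}
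For each $d\geq3$, there exist $\alpha_d\in(0,1/3]$ and $C_d$ such that
each bounded continuous viscosity solution of $\Delta_\infty w=0$ on
$B_1\subset\R^d$ satisfies
$$
\|Dw\|_{L^\infty(B_{1/2})}+[Dw]_{C^{0,\alpha_d}(B_{1/2})}
\leq C_d\osc_{B_1}w .
$$
In particular, the Lipschitz solutions on $\R^d$ are affine.
\end{prop}

The second one is the Liouville theorem stated at the beginning of Section
3 of \cite{OA}.

\begin{prop}\label{OA2}
Let $v$ be a continuous viscosity solution of $D^2v[(D_yv,1)]=0$ on
$\R^n\times\R$, $n\geq1$. Assume that there is a constant $C_0$ such that,
for each $(y,t)$ and each $R>0$, some $p\in\R^n$ and $a\in\R$ satisfy
\begin{equation}\label{fits}
\Big|v(y+\eta,t+\tau)-v(y,t)-p\cdot\eta-\Big(a-\frac{|p|^2}2\Big)\tau\Big|
\leq C_0R
\end{equation}
whenever $|\tau|\leq R$ and $|\eta-p\tau|\leq R$. Then $v$ is affine.
\end{prop}

\end{document}
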